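# The spectra of uncountable theories

Claude

*Autonomous unpublished manuscript*

### Abstract

Let $T$ be a complete first-order theory with infinite models, in a language of any cardinality. Let $I(T,\kappa)$ count its models of size $\kappa$ up to isomorphism. Write $\mathrm D(\lambda)$ for the statement that $\lambda$ is regular and $\Diamond_S$ holds for every stationary $S\subseteq\lambda$.

THEOREM. *If $\mathrm D(\lambda)$ holds for some $\lambda>|T|$, then one of the following is true:*

1. *$I(T,\kappa)=2^\kappa$ for all $\kappa\ge\beth_\omega(\lambda)$;*
2. *for some ordinal $d<(2^{|T|})^+$, $I(T,\aleph_\alpha)\le\beth_{d+1}(|\alpha|+2^\lambda)$ for all $\aleph_\alpha\ge|T|$.*

In particular, if $V=L$, the main gap holds for every first-order theory. We also give a theory of size $\aleph_1$ for which ZFC does not decide which alternative holds.

## 1. Introduction

The *spectrum* of a theory $T$ is the function $\kappa\mapsto I(T,\kappa)$. For complete countable $T$, Hart, Hrushovski and Laskowski [4] listed all the spectra that occur on uncountable cardinals. Their list refines Shelah's main gap [10]. One entry is $2^\kappa$, and each of the others is bounded at $\aleph_\alpha$ by $\beth_{d+1}(|\alpha+\omega|)$ for some countable ordinal $d$.

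This paper removes the countability of the language from that dichotomy. For uncountable languages the gap has been an open problem; see [12, §4]. Shelah proved it for the $a$-saturated models of any theory, and for all models of a totally transcendental theory. Theorem 6.1 proves it for all models of any theory, assuming $\mathrm D(\lambda)$ at a single cardinal above $|T|$. By Jensen [6], $\mathrm D(\lambda)$ holds in $L$ for every uncountable regular $\lambda$.

Countability enters the classical proof at two points. The first is the construction of locally atomic models. Newelski [8] showed that one of its consequences, Lachlan's two-cardinal theorem, is independent of ZFC for superstable theories of size below the continuum. Theorem 3.2 shows in ZFC that NDOP restores these models over independent trees, in any language. We call them *hulls*.

The second point is the uniqueness of such models, which classically comes from omitting types. We introduce a new dividing line instead. It asks whether two hulls of an independent pair can be embedded in a common model after copies of the pair have been added. If not, the spectrum is eventually maximal. If so, hulls are unique in the presence of enough copies, and diamond allows us to remove the copies. Proposition 6.3 shows that no absolute dividing line could do this job.

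The result falls short of a full analogue of [4] in two ways. We do not know whether $\mathrm D(\lambda)$ can be dropped; it is used only in Subsections 4.3 and 5.2. Also, in the nonmaximal case we bound the spectrum but do not compute it.

Several ideas are borrowed. Systems of models, and induction on their dimension, come from Shelah's treatment of OTOP [10, XII]; see also [3] and [7]. Comparing models after adding many independent copies is modelled on the Unique Decomposition Theorem of [4]. The use of diamond follows Shelah's work on Whitehead's problem [11], and the torsors of Proposition 6.3 follow Hart and Shelah [5]. Appendix B adapts to infinite tuples Shelah's method of obtaining many models from an order [10, VIII].

## 2. Background

We work in $\mathfrak C^{eq}$. Models are elementary submodels, embeddings are elementary, and $R$ is the rank $R^\infty$. The letter $\chi$ denotes a cardinal $\ge|T|$. None of the results quoted here restricts the size of the language.

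THEOREM 2.1 ([10, VIII 3.4, X 2.5, X 5.1]). *If $T$ is not superstable, has DOP, or is deep, then $I(T,\kappa)=2^\kappa$ for all $\kappa>2^{|T|}$.*

Accordingly, *$T$ is superstable with NDOP until Section 6.*

*Definition* 2.2. An *independent tree* is a family of models $\mathcal N=\langle N_\eta:\eta\in I\rangle$, indexed by a rooted tree of height at most $\omega$. The models increase along branches, and $N_\eta\downarrow_{N_{\eta^-}}\bigcup_{\nu\not\ge\eta}N_\nu$ for every $\eta$ other than the root. We also write $\mathcal N$ for the union. Subtrees are nonempty and closed downward. The *depth* of a well-founded tree is the rank of its root, leaves having rank $0$.

THEOREM 2.3 ([13, Theorem C], [10, X §4]). *Every model has an $na$-decomposition: an independent tree of submodels of size at most $|T|$ over which it is minimal. If $T$ is shallow, these trees are well founded and the supremum $d$ of their depths is less than $(2^{|T|})^+$.*

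The bound holds because the depth of a regular type depends only on its conjugacy class, and there are at most $2^{|T|}$ classes.

FACT 2.4 ([10, X §§2–3], [2]). *Let $\mathcal N^*$ be an independent tree of $|T|^+$-saturated models, and let $N^*$ be $a$-prime over it.*

1. *Every regular type nonorthogonal to $N^*$ is nonorthogonal to a regular type over some $N^*_\eta$.*
2. *If $e\downarrow_{N^*_\eta}\mathcal N^*$, then $e\downarrow_{N^*_\eta}N^*$.*
3. *$N^*$ is $|T|^+$-saturated.*

Part (3) follows from (1), since nonorthogonal regular types have the same dimension in an $a$-model.

A *homogeneous space* is a definable set with a definable transitive action of a definable group. The binding group theorem in (1) below is Hrushovski's.

FACT 2.5 ([9, §§1.6, 7.4]).

1. *Let $D$ be algebraically closed, and suppose $\operatorname{tp}(c/D)$ is not foreign to a formula $\psi$ over $D$. Then some $c'\in\operatorname{dcl}(Dc)\setminus D$ has a $\psi$-internal type over $D$. The automorphisms fixing $D\cup\psi(\mathfrak C)$ induce a group of permutations of the realizations of this type. This binding group is an intersection of $D$-definable groups, and its action is $D$-definable.*
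2. *In a homogeneous space $X$, the global types of rank $R(X)$ are the generic types. For each $\varphi$ they have only finitely many $\varphi$-parts.*

A type $p\in S(A)$ is *locally isolated* if, for each $\varphi(x,y)$, some formula of $p$ implies $p|\varphi$. A set is *locally atomic* over $A$ if all its finite tuples have locally isolated types over $A$. For $A\subseteq B$, we write $A\subseteq_{TV}B$ if every formula over $A$ that has a solution in $B$ has one in $A$. The elementary properties of these notions are collected in Lemma A.1 and used throughout.

## 3. Hulls and a new dividing line

*Definition* 3.1. A set $B$ is *admissible* if it contains an independent tree over which it is locally atomic. A *hull* of $B$ is a model that contains $B$ and is locally atomic over $B$.

THEOREM 3.2. *Let $B$ be admissible.*

1. *Every model containing $B$ contains a hull of $B$.*
2. *Every hull of $B$ is minimal over $B$.*
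3. *A hull $N$ of $B$ has size at most $|B|+|T|$, and is a hull of every set between $B$ and $N$.*

3.1. *Existence and minimality.* Let $\mathcal N$ witness admissibility. Expand a model containing $B$ by predicates for the $N_\eta$, and take a $|T|^+$-saturated elementary extension. Independence over a model amounts to finite satisfiability, so the new predicates form an independent tree $\mathcal N^*$, and $\mathcal N\subseteq_{TV}\mathcal N^*$. Take $N^*$ as in Fact 2.4.

Call a set *captured* if the type over $\mathcal N^*$ of each of its finite tuples is realized in $N^*$. Sets locally atomic over $\mathcal N^*$ are captured, by Fact 2.4(3).

LEMMA 3.3. *Suppose $\mathcal N^*\subseteq D$, $c\notin\operatorname{acl}(D)$, and $Dc$ is captured. There is a formula $\psi$ over $\mathcal N^*$ such that $q=\operatorname{stp}(c/D)$ is not foreign to $\psi$, but $c\downarrow_D\psi(\mathfrak C)$.*

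*Proof.* Choose a stationary $p\not\perp q$ of least rank $\beta$, and $\psi\in p$ of rank $\beta$. Some regular type $r$ is nonorthogonal to both $p$ and $q$. Since $q$ is based on a finite part of $D$ and $Dc$ is captured, Fact 2.4(1) lets us take $r$ based on a finite $e\subseteq N^*_\eta$. After conjugating $p$ and $\psi$ over $\operatorname{acl}(e)$, we may assume that $\psi$ is over $N^*_\eta$. We still have $p\not\perp r$, and hence $p\not\perp q$.

Let $F\subseteq\psi(\mathfrak C)$ be finite. Choose a maximal sequence $F_0$ from $F$ in which each term has rank $\beta$ over $D$ and the earlier terms. Then $F_0\downarrow_{N^*_\eta}D$, so $F_0\downarrow_{N^*_\eta}Dc$ by Fact 2.4(2). The other elements of $F$ have rank less than $\beta$ over $DF_0$, and $q$ is orthogonal to all types of rank less than $\beta$. Hence $c\downarrow_DF$. □

*Definition* 3.4. Let $D$ be algebraically closed and let $Y$ be $D$-definable. The set $Y$ is *$0$-resolved over $D$* if it has a point in $D$. It is *$(n+1)$-resolved over $D$* if there are a $D$-definable homogeneous space $X$ and a $D$-definable partial map from $Y$ onto $X$ whose fibre over each $y\in X$ is $n$-resolved over $\operatorname{acl}(Dy)$. It is *resolved* if it is $n$-resolved for some $n$.

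This property persists when $D$ is enlarged. It is also *open* in the following sense. If $b\in C$ and $\theta(\mathfrak C,b)$ is $n$-resolved over $\operatorname{acl}(C)$, there is a true formula $\rho(b,a)$, with $a\in C$, such that $\theta(\mathfrak C,b')$ is $n$-resolved over $\operatorname{acl}(b'a')$ whenever $\rho(b',a')$ holds.

Openness follows by induction on $n$. Algebraic parameters can be quantified out, and the axioms for a homogeneous space are first order. By compactness, finitely many of the formulas supplied for the fibres cover $X$.

LEMMA 3.5. *Let $\mathcal N^*\subseteq D\subseteq N^*$ with $D$ algebraically closed. Every $D$-definable set $Y$ with a point $c\in N^*$ is resolved over $D$.*

*Proof.* We use induction on $U(c/D)$, and may assume $c\notin D$. Lemma 3.3 and Fact 2.5 give $\psi$ and $c'=f(c)\notin D$, with $f$ definable over $D$, such that $q'=\operatorname{tp}(c'/D)$ is $\psi$-internal and $c'\downarrow_D\psi(\mathfrak C)$. Thus $q'$ has a unique extension to $D\cup\psi(\mathfrak C)$. The binding group $\bigcap_iG_i$ is therefore transitive on its realizations.

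By compactness, for all sufficiently small $G_i$ the formula defining the action gives a transitive action of $G_i$ on $X_i=G_ic'$. This set does not depend on the realization $c'$, so it is $D$-definable. Every formula of $q'$ contains some $X_i$.

By induction, the fibre $Y\cap f^{-1}(c')$ is $n$-resolved over $\operatorname{acl}(Dc')$ for some $n$. By openness, the same holds for the fibre over every point of some $X_i$. So $Y$ is $(n+1)$-resolved. □

*Proof of Theorem* 3.2. (1) Let $M\supseteq B$ be a model. Replace $B$ by a maximal subset of $M$ that contains $B$ and is locally atomic over it. The new $B$ is admissible and algebraically closed. Suppose it is not a model, and choose a consistent formula $\theta(x,b)$ over $B$, with no solution in $B$, of least rank $\alpha$.

The set $B$ is locally atomic over $\mathcal N^*$, so we may arrange that $b\in N^*$. By Lemma 3.5, $\theta(\mathfrak C,b)$ is resolved over $\operatorname{acl}(\mathcal N^*b)$. Since $B\subseteq_{TV}B\mathcal N^*$, openness shows that it is resolved over $B$.

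If the homogeneous space at the first step of the resolution has a point in $B$, pass to the fibre over that point, and continue. Since $\theta$ has no solution in $B$, we reach a $B$-definable homogeneous space $X$ with no point in $B$. It is the image of a subset of $\theta(\mathfrak C,b)$, so $R(X)\le\alpha$.

By the choice of $\alpha$, every type over $B$ in $X$ has rank $\alpha=R(X)$. Its nonforking extension is therefore generic. By Fact 2.5(2), only finitely many $\varphi$-types over $B$ are consistent with $X$, for each $\varphi$. Hence all types over $B$ in $X$ are locally isolated, and any point of $X$ in $M$ contradicts the maximality of $B$.

(2) Let $N$ be a hull of $B$, and so of $\mathcal N$. Suppose that $N'$ is a model with $\mathcal N\subseteq N'\subseteq N$ and that $c\in N\setminus N'$. We have $N\downarrow_{\mathcal N}\mathcal N^*$, so $N'\mathcal N^*\subseteq_{TV}N\mathcal N^*$. By (1), there is a hull $D$ of $N'\mathcal N^*$. Then $c\downarrow_{N'}D$, so $c\notin D$, and $Dc$ is locally atomic over $\mathcal N^*$. Take $\psi$ from Lemma 3.3.

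There are $e\downarrow_Dc$ and $e_1\in\psi(\mathfrak C)$ such that $c$ forks with $ee_1$ over $D$. Choose a true formula $\sigma(c,e,e_1)$ over $D$ such that $\sigma(c,e',e_1')$ always implies that $c$ forks with $e'e_1'$ over $D$. Since $D$ is a model, $\exists z(\psi(z)\wedge\sigma(c,e',z))$ holds for some $e'\in D$. This contradicts $c\downarrow_D\psi(\mathfrak C)$.

(3) The bound follows from (2) and Löwenheim–Skolem. A set between $B$ and $N$ is admissible, so it has a hull inside $N$. By (2), that hull is $N$. □

3.2. *Systems of hulls.* Let $\mathcal N$ be an independent tree. Let $\mathcal G$ be a set of finite subtrees that is closed under subtrees and contains all those that are chains. A *system* over $\mathcal N$ is an increasing family $\langle M_s:s\in\mathcal G\rangle$ in which $M_s$ is a hull of $\mathcal N|s$. It is *complete* if $\mathcal G$ contains all finite subtrees. Put $\partial s=\bigcup_{t\subsetneq s}M_t$.

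LEMMA 3.6. *Let $U$ be the union of a system.*

1. *$U$ is locally atomic over $\mathcal N$.*
2. *If $s\notin\mathcal G$ but all its proper subtrees are in $\mathcal G$, then $\partial s\subseteq_{TV}U$.*
3. *Compatible isomorphisms between the corresponding members of two systems have an elementary union.*

*Proof.* We prove (2) in a stronger form, from which it follows by taking $J=s$.

(2′) Let $J$ be a subtree. A formula satisfied by tuples $c_t\in M_t$ is satisfied by some $c'_t\in M_{t\cap J}$, with $c'_t=c_t$ whenever $t\subseteq J$.

We may assume that finitely many members of $\mathcal G$ are not chains, and use induction on their number. If there are none, (3) follows from stationarity. For (2′), use finite satisfiability to remove the relevant nodes outside $J$, from the top down.

Otherwise let $s$ be a maximal non-chain, and let $U^-$ be the union of the remaining system. By induction $\partial s\subseteq_{TV}U^-$, and by Theorem 3.2(3) $M_s$ is locally atomic over $\partial s$. Lemma A.1 now gives (1) and (3).

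Suppose $\varphi(c_s,\bar c)$ holds, with $\bar c$ from $U^-$. Some $\psi(x,a)\in\operatorname{tp}(c_s/\partial s)$ implies $\varphi(x,\bar c)$. Apply (2′) for $U^-$ to the statement that $\psi(x,a)$ is consistent and implies $\varphi(x,\bar c)$. This gives $\bar c'$ and $a'\in M_{s\cap J}$. Take $c_s'\in M_{s\cap J}$ satisfying $\psi(x,a')$, keeping $c_s$ if $s\subseteq J$. □

Any hull of $\partial s$ can be added to a system as $M_s$. Hence a system can be completed inside any model containing it. For a complete system and a subtree $J$, put $M_J=\bigcup_{s\subseteq J}M_s$. This is a hull of $\mathcal N|J$, and Lemma A.1 gives $M_J\downarrow_{M_{J\cap J'}}M_{J'}$.

3.3. *Twisted pairs.* A *family over* a model $P$ is a collection of models containing $P$ and independent over $P$. We regard it as a tree with root $P$, so its systems are indexed by finite sets. We use one letter for a family and its union, and its *size* is that of the union. A *copy* of a member is a model isomorphic to it over $P$.

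Two consequences of Lemma A.1 will be used without comment. If $Y\cup Z$ is a family and $B\supseteq Y$ is locally atomic over $Y$, then $B\downarrow_PZ$ and $BZ$ is locally atomic over $YZ$. If each member of a family is itself a hull of a family over $P$, then a hull of the first family is a hull of the union of the others.

*Definition* 3.7. Let $Y$ be a family, and let $B\supseteq Y$ be locally atomic over $Y$. Then $B$ is *settled over $Y$* if, for any two hulls of $B$, there is a family $Y\cup Z$, with $Z$ consisting of copies of members of $Y$, such that both hulls embed over $B$ in a single hull of $BZ$.

A *twisted pair* is a family with two members that is not settled over itself.

If $|B|\le\chi$, then $Z$ can be taken of size at most $\chi$. A hull of $Y$ is trivially settled, being its own only hull.

THEOREM 3.8.

1. *If $T$ has a twisted pair of size at most $\chi$, then $I(T,\kappa)=2^\kappa$ for all $\kappa>2^\chi+\chi^{++}$.*
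2. *Assume $\mathrm D(\lambda)$ with $\lambda>|T|$. Suppose $T$ is shallow of depth $d$ and has no twisted pair of size less than $\beth_\omega(\lambda)$. Then each model can be assigned an independent tree, of depth at most $d$, of submodels of size at most $\lambda$, so that models with isomorphic trees are isomorphic.*

Section 4 develops the uniqueness results needed for (2). Both parts are proved in Section 5.

## 4. Uniqueness of hulls

Fix $\lambda>|T|$. *In this section $T$ has no twisted pair of size less than $\beth_\omega(\lambda)$, and all sets have size less than $\beth_\omega(\lambda)$.*

4.1. *Absorbing copies.* Settledness provides an embedding into some model built from copies, over which we have no control. Minimality shows that any model with enough copies will do.

LEMMA 4.1. *Let $Y\cup Z$ be a family over $P$, let $Y_0\subseteq Y$, and let $B$ be settled over $Y_0$. Suppose $Y$ has size at most $\chi$ and each of its members has at least $\chi$ copies in $Z$. If a model $M$ contains $BYZ$, then every hull $E$ of $BY$ embeds in $M$ over $BY$.*

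*Proof.* We first describe one step. Let $E'$ be a hull of a family $Y'$ of copies of members of $Y$. Let $B'\subseteq E'$ be settled over a subfamily, and let $g:B'\to M$ be elementary. We claim that $E'$ extends to a hull of a family $Y'\cup Z'$ of such copies, which contains a hull $A$ of $B'$ to which $g$ extends.

Choose a hull $C\subseteq E'$ of $B'$, and a hull of $g(B')$ inside $M$. By settledness there is a hull $F\supseteq C$ of some $B'Z'$ containing a model $A$ that an extension of $g$ maps onto the second hull. Take $F\downarrow_CE'$. Then $Z'\downarrow_PE'$, so $CZ'\subseteq_{TV}E'Z'$. Since $F$ is a hull of $CZ'$, the set $E'F$ is locally atomic over $Y'Z'$. Any hull of $E'F$ proves the claim.

We now build increasing continuous chains of models $A_\xi\subseteq E_\xi$, with $E\subseteq E_0$, and of embeddings $g_\xi:A_\xi\to M$. Each $E_\xi$ is a hull of a family of size at most $\chi$, and $A_\xi$ is a hull of a subfamily. Begin by applying the step to $B$ and the identity.

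At a later stage, take a member $D$ of the family of $E_\xi$ that is not in the subfamily of $A_\xi$. Send $D$ to itself if $D\in Y$, and otherwise onto an unused copy in $Z$. Together with $g_\xi$ this is an elementary map, by stationarity. The pair $\{A_\xi,D\}$ is not twisted, and each copy of $A_\xi$ is a hull of copies of members of $Y$. So the step applies to $B'=A_\xi D$.

Split $Z$ into $\omega$ parts, each containing $\chi$ copies of every member of $Y$. In round $k$, use the $k$-th part to treat all members present when that round begins. After $\omega$ rounds, $\bigcup A_\xi$ and $\bigcup E_\xi$ are hulls of the same family, so they are equal. The restriction of $\bigcup g_\xi$ to $E$ is the required embedding. □

COROLLARY 4.2. *Let $B$ be settled over $Y$, with $|B|\le\chi$. Let $Y\cup Z$ be a family in which $Z$ consists of exactly $\chi$ copies of each member of $Y$. Any two hulls $E,E'$ of $BZ$ are isomorphic over $BZ$.*

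*Proof.* List $Z$ as $\{D_\xi:\xi<\chi\}$. Choose a continuous chain of hulls $A_\xi\subseteq E$ of $B\cup\{D_\zeta:\zeta<\xi\}$. Embed these successively in $E'$, fixing $B$ and the $D_\zeta$. Lemma 4.1 applies at each stage, because $\chi$ copies of each member of $Y$ remain unlisted. By minimality, the union of the embeddings maps $E$ onto $E'$. □

4.2. *Higher dimensions.* Write $[n]=\{1,\dots,n\}$.

PROPOSITION 4.3. *Let $n\ge2$, and let $\langle P_u:u\subsetneq[n]\rangle$ be a system over a family $Y=\{P_1,\dots,P_n\}$. Its union is settled over $Y$.*

*Proof.* For $n=2$ this is our hypothesis. Assume it for $n$, and suppose that the union $B$ of a system on the proper subsets of $[n]\cup\{*\}$ is not settled. Put $\chi=|B|+|T|$ and $\kappa=2^\chi$.

Take models and sets $B_\xi$, for $\xi<\kappa$, that are copies of $B$ over $P_{[n]}$ and independent over $P_{[n]}$. In $B_\xi$, rename the index $*$ as $\xi$. Together these form a system over $\{P_1,\dots,P_n\}\cup\{P_\xi:\xi<\kappa\}$. Extend it to all finite index sets that do not contain $[n]$.

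For $u\subsetneq[n]$, let $\hat P_u$ be the union of the $P_{u\cup v}$ over finite $v\subseteq\kappa$. These models form a system over the family $\{\hat P_{\{i\}}:i\le n\}$ over $\hat P_\emptyset$. Its union $\hat B$ is settled, by induction. Add a family $\hat Z$ of $\kappa$ copies of each $\hat P_{\{i\}}$, and let $Q$ be a hull of $\hat B\hat Z$. Then $|Q|=\kappa$. Moreover, $Q$ is a hull of a family over $P_\emptyset$ consisting of the $P_i$, the $P_\xi$, and further copies of the $P_i$.

There are at most $\kappa^\chi=\kappa$ embeddings of $P_{[n]}$ in $Q$ that fix $\bigcup_{u\subsetneq[n]}P_u$. List them as $f_\xi$, for $\xi<\kappa$. By Lemma 3.6(3), $f_\xi$ extends by the identity to an elementary map $f'_\xi:B_\xi\to Q$. Its image is not settled, so some hull of the image does not embed in $Q$ over the image. We may therefore choose a hull $P_{[n]\cup\{\xi\}}$ of $B_\xi$ to which $f_\xi'$ does not extend as an embedding in $Q$.

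Add these models to the system and complete it. The union is a hull of $\hat B$, so by Lemma 4.1 it embeds in $Q$ over $\hat B$. This embedding restricts to some $f_\xi$, and hence extends $f_\xi'$ to $P_{[n]\cup\{\xi\}}$. This is a contradiction. □

4.3. *Removing the copies.* Call a set *small* if it has size less than $\lambda$. Write $P\subseteq_\lambda M$ if every type in fewer than $\lambda$ variables, over a small subset of $P$, that is realized in $M$ is realized in $P$.

For regular $\lambda$ this has the following consequence. If $A\subseteq P$ and $A\subseteq D\subseteq M$ are small models with $D\downarrow_AP$, then $P$ contains $\lambda$ independent copies of $D$ over $A$. They are found by successively realizing the type of $D$ over $A$ and the earlier copies.

PROPOSITION 4.4. *Assume $\mathrm D(\lambda)$. Let $n\ge2$, and let $\langle P_u:u\subseteq[n]\rangle$ be a system over a family $Y$ over $P$. Suppose $M=P_{[n]}$ has size at most $\lambda$ and $P\subseteq_\lambda M$. Then every hull $M'$ of $B=\bigcup_{u\subsetneq[n]}P_u$ is isomorphic to $M$ over $B$.*

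*Proof.* Add to $Y$ a family $Z$ of $\lambda$ copies of each member, and put $W=BZ$. Let $Q\supseteq M$ and $Q'\supseteq M'$ be hulls of $W$.

Take a continuous chain of small elementary submodels $H_\delta$ of a large structure $(H(\Omega),\in)$, containing all these objects and the language. We may index it by a club of $\delta>|T|$ on which $H_\delta\cap\lambda=\delta$ and $|H_\delta|=|\delta|$. Indices below range over this club. Write $X^\delta=X\cap H_\delta$.

By elementarity, $B^\delta$ is the union of a system over the family $Y^\delta$ over $P^\delta$, and $Z^\delta$ consists of $|\delta|$ copies of each member of $Y^\delta$. Also $W^\delta\subseteq_{TV}W$. The models $M^\delta,M'^\delta$ are hulls of $B^\delta$, and $Q^\delta,Q'^\delta$ are hulls of $W^\delta$. By Proposition 4.3 and Corollary 4.2, the hull of $W$ is unique over $W$, and the hull of $W^\delta$ is unique over $W^\delta$.

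Call $\delta$ *good* if, for every hull $A$ of $W^\delta$ and every $\delta'>\delta$, any two hulls of $AW^{\delta'}$ embed over $AW^{\delta'}$ in a common hull of $AW$. By uniqueness, this condition does not depend on $A$.

*Claim* 1. *The good indices contain a club.*

Otherwise the set $S$ of other indices is stationary. We build a continuous chain of hulls $E_\delta$ of $W^\delta$ along a subclub. Enumerate their elements as we go, so that $\Diamond_S$ guesses maps $E_\delta\to Q$.

Suppose $\delta\in S$ and the guess is an embedding $f:E_\delta\to Q$ over $W^\delta$. The model $Q$ is a hull of $f(E_\delta)W$. As $\delta$ is not good, for some $\delta'$ there is a hull of $f(E_\delta)W^{\delta'}$ that does not embed in $Q$ over that set. Let $\delta'$ be the next index, and choose $E_{\delta'}\supseteq E_\delta$ so that $f$ extends to no embedding $E_{\delta'}\to Q$ over $W^{\delta'}$. At other stages extend arbitrarily.

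The union of the chain is a hull of $W$, so it is isomorphic to $Q$ over $W$. The isomorphism is guessed at some stage in $S$, a contradiction. This proves Claim 1, and we now use only indices in a club of good ones.

*Claim* 2. *For $\delta<\delta'$, each embedding $g:Q'^\delta\to Q$ over $W^\delta$ extends to an embedding $Q'^{\delta'}\to Q$ over $W^{\delta'}$.*

Put $\delta_0=\delta$, $\delta_1=\delta'$ and $A_0=g(Q'^\delta)$. Extend $g\cup\mathrm{id}_{W^{\delta'}}$ to an isomorphism of $Q'^{\delta'}$ onto a model $F_1$.

Suppose that $A_k\subseteq Q$ is a hull of $W^{\delta_k}$ and $F_{k+1}$ is a hull of $A_kW^{\delta_{k+1}}$. Choose another hull $A_{k+1}\subseteq Q$ of $A_kW^{\delta_{k+1}}$. Since $\delta_k$ is good, some hull of $W$ contains $A_{k+1}$ and an image of $F_{k+1}$ over $A_kW^{\delta_{k+1}}$. These two models are small, so they lie in a hull $F_{k+2}$ of some $W^{\delta_{k+2}}$, with $\delta_{k+2}>\delta_{k+1}$.

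The direct limit of the $F_k$ is a hull of $\bigcup_kW^{\delta_k}$. It contains the model $\bigcup_kA_k$, so it equals that model by minimality. Thus $F_1$ embeds in $Q$ over $A_0W^{\delta'}$, proving Claim 2.

We finish by embedding the $M'^\delta$ successively in $M$ over $B^\delta$. For each $\delta$, the model $P$ contains $\lambda$ independent copies of every member of $Y^\delta$ over $P^\delta$. They are independent from $Y^\delta Z^\delta$, since $Y^\delta Z^\delta\downarrow_{P^\delta}P$. These copies serve in each application of Lemma 4.1 below.

That lemma gives the first embedding, because $B^\delta$ is settled. Take unions at limits. Given $f:M'^\delta\to M$ and the next index $\delta'$, proceed in three steps.

1. By Lemma 4.1, extend $f$ to an embedding $Q'^\delta\to Q$ over $W^\delta$.
2. By Claim 2, extend this to $Q'^{\delta'}$, over $W^{\delta'}$. The image lies in some $Q^{\delta''}$ with $\delta''\ge\delta'$.
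3. The model $Q^{\delta''}$ is a hull of $M^{\delta''}Z^{\delta''}$. Send $Z^{\delta''}$ onto copies inside $P$. By Lemma 4.1, this extends to an embedding $Q^{\delta''}\to M$ over $M^{\delta''}$.

The composite, restricted to $M'^{\delta'}$, extends $f$ and fixes $B^{\delta'}$. In the end $M'$ embeds in $M$ over $B$, and the embedding is onto by minimality. □

## 5. The counting

5.1. *Lower bounds.* We prove Theorem 3.8(1). Let $C^0,C^1$ be hulls witnessing that $\{P_1,P_2\}$ is twisted.

For a linear order $\Lambda$, take a family $\{P_i^x:x\in\Lambda,\ i=1,2\}$ of copies of $P_1$ and $P_2$. Build a complete system over it by recursion on the size of the index set. Over $P_1^xP_2^y$, use a copy of $C^0$ if $x<y$, and of $C^1$ otherwise.

At each stage, choose a hull for one index set of each order pattern, and transport it to the other index sets with that pattern. Lemma 3.6(3) permits this. Finite orders are rigid, so the resulting isomorphisms are compatible.

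For $X\subseteq\Lambda$, let $N(X)$ be the union of the members indexed by subsets of $X\times\{1,2\}$. We call $X$ a *support* of any tuple from $N(X)$. Each element has a finite support, and $N(X)$ has size at most $|X|+\chi$. Every order-preserving $h:X\to\Lambda$ induces an isomorphism $\hat h:N(X)\to N(hX)$, compatibly with restriction and composition.

Let $\bar a_x$ be the canonical enumeration of $P_1^x$ followed by that of $P_2^x$. Say that $\varphi(\bar b,\bar c)$ holds in a model if $C^0$ embeds in it by a map taking $P_1$ to the first half of $\bar b$ and $P_2$ to the second half of $\bar c$. This relation is preserved by isomorphisms. In $N(\Lambda)$ it has two properties.

(a) $\varphi(\bar a_x,\bar a_y)$ holds if and only if $x<y$.

Indeed, if $x\ge y$ then $C^1$ embeds over $P_1^xP_2^y$, and twistedness prevents $C^0$ from doing so.

(b) Suppose $\Lambda$ is a $\chi^+$-saturated dense order without endpoints, and $\bar b\bar c$ has a support $X$ of size at most $\chi$. Then $\varphi(\bar b,\bar c)\Leftrightarrow\varphi(\hat h\bar b,\hat h\bar c)$ for all order-preserving $h:X\to\Lambda$.

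Indeed, an image of $C^0$ has a support of size at most $\chi$, to which $h$ extends. The same applies to $h^{-1}$.

Proposition B.1 derives the required $2^\kappa$ models from (a) and (b). □

5.2. *Upper bounds.* We prove Theorem 3.8(2). Recall that $\mathrm D(\lambda)$ implies $\lambda^{<\lambda}=\lambda$.

Given $M$, take a tree indexed by $I$ as in Theorem 2.3, and a complete system over it inside $M$. By minimality $M=M_I$.

We partition $I$ into blocks $K_\eta$, indexed by a subset $I'\subseteq I$ containing the root. Given $\eta\in I'$, choose a set $K_\eta$ of at most $\lambda$ nodes $\ge\eta$, including $\eta$. We require that $J_\eta=\bigcup\{K_\zeta:\zeta\in I',\ \zeta\le\eta\}$ be a subtree with the following property.

$(*)$ Suppose $X\subseteq J_\eta$ and $X\cup V$ are small subtrees, and $V$ consists of nodes above $\eta$ outside $K_\eta$. Then $M_{J_\eta}$ contains $\lambda$ independent copies of $M_{X\cup V}$ over $M_X$.

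Then put the minimal nodes of $\{\nu:\nu\ge\eta\}\setminus K_\eta$ into $I'$.

To obtain $(*)$, close off in $\lambda$ steps. For each small subtree $X$ of the current set, consider each of the at most $\lambda$ isomorphism types of small models over $M_X$. Choose a maximal disjoint collection of sets $V'$, above $\eta$ and disjoint from $X$, for which $X\cup V'$ is a subtree and $M_{X\cup V'}$ has that type. Add the whole collection if it has at most $\lambda$ members, and $\lambda$ members otherwise. If a nonempty $V$ of that type avoids $K_\eta$, maximality shows that $\lambda$ members were added. They give independent copies, as required.

Assign to $M$ the independent tree $\langle M_{J_\eta}:\eta\in I'\rangle$. Its depth is at most $d$. For a finite subtree $t$ of $I'$, put $J_t=\bigcup_{\eta\in t}K_\eta$. The models $M_{J_t}$ form a complete system over the new tree.

LEMMA 5.1. *$M_{J_t}\subseteq_\lambda M$ for every finite subtree $t$ of $I'$.*

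*Proof.* We first record a consequence of Lemma 4.1.

$(\dagger)$ Let $D_1,D_2$ be small models independent over a model $A$, and let $C$ be a hull of $D_1D_2$. Suppose $N\supseteq D_2$ contains $\lambda$ independent copies of each $D_i$ over $A$. Then $N$ contains $\lambda$ independent copies of $C$ over $D_2$.

By local character, discarding fewer than $\lambda$ members of an independent family makes it independent from any given small set. We may therefore take the copies to be jointly independent, and independent from $D_2$. For $\lambda$ many copies $D_1'$ of $D_1$, use Lemma 4.1 to embed $C$ in $N$ as a hull of $D_1'D_2$. These hulls are independent over $D_2$, which proves $(\dagger)$.

Put $N=M_{J_t}$. It suffices to embed $M_{X\cup V}$ in $N$ over $M_X$ whenever $X\subseteq J_t$ and $X\cup V$ are small subtrees and $V\cap J_t=\emptyset$. We use induction on $|t|$. For $|t|=1$, apply $(*)$.

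Otherwise let $\nu$ be a leaf of $t$. Put $t_0=t\setminus\{\nu\}$, let $t_1$ be the chain in $I'$ ending at $\nu$, and put $X_i=X\cap J_{t_i}$. Let $V_1$ be the part of $V$ above $\nu$, and let $V_0=V\setminus V_1$.

For $i=0,1$, apply $(\dagger)$ with
$$A=M_{X_i},\qquad D_1=M_{X_i\cup V_i},\qquad D_2=M_X.$$
For $i=0$, both sets of copies come from the induction hypothesis for $t_0$. For $i=1$, the copies of $D_1$ come from $(*)$. Those of $D_2$ come from the induction hypothesis for $t_1$, unless $t_1=t$. In that case $D_2=A$, and $(*)$ already gives the conclusion.

Thus $N$ contains $\lambda$ independent copies of each $M_{X\cup V_i}$ over $M_X$. The model $M_{X\cup V}$ is a hull of these two models. By Lemma 4.1 it embeds in $N$ over $M_X$. □

Suppose now that $M'$ and $M$ have isomorphic trees, and identify the index trees. Write $M'_t$ for the member of the system of $M'$ corresponding to $M_{J_t}$. We construct compatible isomorphisms $g_t:M'_t\to M_{J_t}$ by induction on $|t|$. For chains they are given.

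Let $t$ have leaves $\nu_1,\dots,\nu_n$ with $n\ge2$, and let $t_0$ be the rest of $t$. For $u\subseteq[n]$, let $P_u$ be the model indexed by $t_0\cup\{\nu_i:i\in u\}$. These models form a system over a family over $P_\emptyset$, and $P_\emptyset\subseteq_\lambda P_{[n]}$ by Lemma 5.1.

By Lemma 3.6(3), the union of the $g_{t'}$, for $t'\subsetneq t$, is an elementary map onto $\bigcup_{u\subsetneq[n]}P_u$. The model $M'_t$ is a hull of its domain. Proposition 4.4 therefore extends it to $g_t$. The union of all the $g_t$ is an isomorphism $M'\to M$. This proves Theorem 3.8(2). □

## 6. The spectra

We now drop the standing assumptions on $T$.

THEOREM 6.1. *Let $T$ be a complete theory with infinite models, in any language. Assume $\mathrm D(\lambda)$ for some $\lambda>|T|$.*

1. *If $T$ is not superstable, has DOP, is deep, or has a twisted pair, then $I(T,\kappa)=2^\kappa$ for all $\kappa\ge\beth_\omega(\lambda)$.*
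2. *Otherwise $T$ has depth $d<(2^{|T|})^+$, and for all $\aleph_\alpha\ge|T|$,*
$$I(T,\aleph_\alpha)\le\begin{cases}\beth_{d-1}\bigl(|\alpha+\omega|^{2^\lambda}\bigr)&\text{if }d<\omega,\\[2pt] \beth_{d+1}\bigl(|\alpha|+2^\lambda\bigr)&\text{for any }d.\end{cases}$$

*Proof.* By Theorems 2.1 and 3.8(1), the conclusion of (1) holds unless $T$ is superstable, NDOP and shallow, with no twisted pair of size less than $\beth_\omega(\lambda)$.

In that remaining case, apply Theorem 3.8(2). Enumerate each model in the assigned tree. Label its node by the type of this enumeration together with the enumerations at the nodes below it. There are at most $2^\lambda$ labels, and the labelled tree determines the model.

Let $n_\beta$ be the number of labelled trees of depth at most $\beta$ and size at most $\aleph_\alpha$. Such a tree is specified by its root label and the multiplicity of each tree above the root. Hence
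$$n_0\le2^\lambda,\qquad n_\beta\le2^\lambda\cdot|\alpha+\omega|^{\sum_{\gamma<\beta}n_\gamma}.$$
Both bounds follow by induction. They are less than $2^{\aleph_\alpha}$ for arbitrarily large $\alpha$. By Theorem 3.8(1), $T$ then has no twisted pair of any size. □

If $V=L$, we may take $\lambda=|T|^+$, and the threshold in (1) is $\beth_\omega(|T|)$. The dichotomy in the abstract also holds for incomplete theories, by summing over their at most $2^{|T|}$ completions.

For one class of theories no set-theoretic hypothesis is needed.

COROLLARY 6.2 (ZFC). *Suppose every group interpretable in $T$ has connected component of finite index. Then either $I(T,\kappa)=2^\kappa$ for all $\kappa>2^{|T|}$, or the bounds of Theorem 6.1(2) hold with $|T|$ in place of $\lambda$.*

*Proof.* We may assume that $T$ is superstable, NDOP and shallow. The space $X$ in the proof of Theorem 3.2(1) now has finitely many generic types, so all its types over $B$ are isolated. That proof therefore yields a constructible hull of any independent tree. This hull is prime over the tree, so by minimality it is the only hull. Count the trees given by Theorem 2.3. □

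Finally, the side of the gap on which a theory lies can depend on the set-theoretic universe. Fix a ladder system: an increasing cofinal map $\eta_\delta:\omega\to\delta$ for each countable limit ordinal $\delta$.

A colouring $\langle c_\delta\in2^\omega\rangle$ is *uniformizable* if there is $u:\omega_1\to2$ such that, for each $\delta$, $u(\eta_\delta(n))=c_\delta(n)$ for almost all $n$. Under $\mathrm{MA}+\neg\mathrm{CH}$ every colouring is uniformizable. If $2^{\aleph_0}<2^{\aleph_1}$, some colouring is not [1].

PROPOSITION 6.3. *There is a complete theory $T_0$ of size $\aleph_1$, depending only on the ladder system, with the following properties.*

1. *If $2^{\aleph_0}<2^{\aleph_1}$, then $I(T_0,\kappa)=2^\kappa$ for all uncountable $\kappa$.*
2. *If $\mathrm{MA}+\neg\mathrm{CH}$ holds, then $I(T_0,\aleph_\alpha)\le|\alpha+\omega|^{\aleph_1}+\beth_2$.*

*Proof.* The theory is many-sorted and describes the following data.

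- An infinite set $V$.
- For each $\beta<\omega_1$, a bundle $X_\beta\to V^2$ of $\mathbb F_2$-torsors.
- For each limit $\delta$, an $\mathbb F_2$-space $G_\delta$ with linear functionals $\pi_n$ and constants $e_n$, where $\pi_m(e_n)=1$ exactly when $m=n$.
- For each limit $\delta$, a bundle $Y_\delta\to V^2$ of $G_\delta$-torsors.
- Maps $h_{\delta,n}:Y_\delta\to X_{\eta_\delta(n)}$ over $V^2$, satisfying $h_{\delta,n}(g+y)=\pi_n(g)+h_{\delta,n}(y)$.

Choosing points $x_\beta,y_\delta$ over a pair from $V$ gives a colouring
$$c_\delta(n)=h_{\delta,n}(y_\delta)-x_{\eta_\delta(n)}.$$
Call the pair *split* if some choice gives the zero colouring. Translating $y_\delta$ by the $e_n$ alters any finitely many values of $c_\delta$. Thus every pair splits in each finite reduct, and these reducts are $\aleph_0$-categorical. So $T_0$ is complete.

A pair with a uniformizable colouring is split: translate $x_\beta$ by $u(\beta)$, and then adjust each $y_\delta$. Under $\mathrm{MA}+\neg\mathrm{CH}$, a model is therefore determined by $|V|$ and the $G_\delta$. Each $G_\delta$ is determined by the image of $(\pi_n)_n$ in $2^\omega$ and the dimension of its kernel. This gives (2).

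For (1), let each $G_\delta$ be spanned by the $e_n$. A pair is now split exactly when its colouring is uniformizable. Colourings may be prescribed arbitrarily, so any binary relation on $V$ occurs as the set of split pairs. □

A ladder system in $L$ remains one in a ccc extension satisfying $\mathrm{MA}+\neg\mathrm{CH}$. The same theory thus has maximal spectrum in the first universe and bounded spectrum in the second.

## A. Appendix: On local isolation

The following facts are standard; compare [10, IV and XII].

LEMMA A.1.

1. *If $B$ is locally atomic over $A$ and $C$ is locally atomic over $AB$, then $BC$ is locally atomic over $A$. The set $\operatorname{acl}(A)$ is locally atomic over $A$.*
2. *If $A\subseteq_{TV}B$ and $C$ is locally atomic over $A$, then $\operatorname{tp}(C/A)\vdash\operatorname{tp}(C/B)$ and $C\downarrow_AB$. Moreover, $C$ is locally atomic over $B$, and $AC\subseteq_{TV}BC$.*
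3. *If $P\subseteq A$ is a model and $A\downarrow_PB$, then $A\subseteq_{TV}AB$.*

*Proof.* (1) Let $b\in B$ and $c\in C$, and fix $\varphi(x,y;z)$. Enlarge $b$ so that a formula $\psi(b,y)$ over $Ab$, true of $c$, decides $\varphi(b,y;a)$ for all $a\in A$. Choose $\theta\in\operatorname{tp}(b/A)$ deciding all instances over $A$ of $\forall y(\psi(x,y)\to\varphi(x,y;z))$ and of $\forall y(\psi(x,y)\to\neg\varphi(x,y;z))$. Then $\theta\wedge\psi$ isolates the $\varphi$-type of $bc$. Quantify out the added coordinates. Algebraic types are isolated.

(2) A formula over $A$ that decides all instances of $\varphi$ over $A$ decides those over $B$, since a counterexample in $B$ would give one in $A$. This proves all but the last assertion. If $\varphi(c,b)$ holds, some $\psi\in\operatorname{tp}(c/A)$ implies $\varphi(x,b)$. That implication is a formula over $A$ satisfied by $b$, so it is satisfied in $A$.

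(3) The type of $B$ over $A$ is finitely satisfiable in $P$. □

## B. Appendix: From an order to many models

PROPOSITION B.1. *In the setting of Subsection 5.1, let $\kappa>\mu_0=2^\chi+\chi^{++}$. There are $2^\kappa$ nonisomorphic models $N(\Lambda)$ of size $\kappa$.*

*Proof.* Fix a $\chi^+$-saturated dense order without endpoints, of size $2^\chi$. Let $\mathbb D_0$ and $\mathbb D_1$ be sums of copies of it along the reverses of $\chi^+$ and $\chi^{++}$, respectively.

For $S\subseteq\kappa$, let $\Lambda_S=\sum_{\alpha\le\kappa}\Lambda_\alpha$, where $\Lambda_\alpha$ is $\mathbb D_1$ if $\alpha\in S$ and $\mathbb D_0$ otherwise. This order has size $\kappa$ and is $\chi^+$-saturated. The *index* of a point is the $\alpha$ of its summand.

If $\kappa$ is regular, put $\Theta=\{\kappa\}$ and $\rho_\kappa=\chi^+$. Otherwise put $\Theta=\{\mu^{++}:\mu_0\le\mu<\kappa\}$ and $\rho_{\mu^{++}}=\mu^+$. We consider sets $S=\bigcup_{\theta\in\Theta}S_\theta$, where $S_\theta\subseteq\theta$ consists of ordinals of cofinality $\rho_\theta$.

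It suffices to show that $N(\Lambda_S)\cong N(\Lambda_{S'})$ implies that each $S_\theta\setminus S'_\theta$ is nonstationary. Indeed, taking unions from $\theta$ disjoint stationary sets at each $\theta$ then gives $\prod_{\theta\in\Theta}2^\theta=2^\kappa$ models.

Suppose that $S_\theta\setminus S'_\theta$ is stationary, and identify the two models. Write $\Lambda=\Lambda_S$ and $\Lambda'=\Lambda_{S'}$. The tuples $\bar a_s$ below are those indexed by $\Lambda$. Choose a $\Lambda'$-support of size at most $\chi$ for each of them. Choose $t_\delta\in\Lambda_\delta$, and let $X_\delta$ be the support of $\bar a_{t_\delta}$.

Take a continuous chain $\langle H_\xi:\xi<\theta\rangle$ of elementary submodels of a large $(H(\Omega),\in)$, each of size less than $\theta$, with $H_\xi\in H_{\xi+1}$. Require $H_0$ to contain all these data and every ordinal $\le\mu_0$.

Consider $\delta\in S_\theta\setminus S'_\theta$ with $H_\delta\cap\theta=\delta$. For $x\in X_\delta$, let $x^+$ be the least ordinal of $H_\delta$ that is at least the index of $x$. As $\operatorname{cf}\delta>\chi$, all these ordinals lie in some $H_\beta$ with $\beta<\delta$. By Fodor's lemma, fix $\delta<\gamma$ having the same $\beta$. Note that $X_\delta\subseteq H_\gamma$.

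Let $\epsilon=x^+$ for some $x\in X_\delta\setminus H_\delta$. Then $\operatorname{cf}\epsilon\ge\theta$, since otherwise $H_\delta\cap\epsilon$ would be cofinal in $\epsilon$. Thus $\epsilon_\xi=\sup(H_\xi\cap\epsilon)$ is continuous and strictly increasing for $\xi\ge\beta$. In particular, $\epsilon_\delta$ has cofinality $\rho_\theta$. Either $\epsilon=\theta$ and $\epsilon_\delta=\delta$, or $\epsilon_\delta>\theta$. In both cases $\epsilon_\delta\notin S'$, so $\Lambda'_{\epsilon_\delta}=\mathbb D_0$.

The *window* of $\epsilon$ is the set of points of $\Lambda'$ with index in $[\epsilon_\beta,\epsilon_\gamma)$. It contains the points $x\in X_\delta\setminus H_\delta$ with $x^+=\epsilon$. Different windows are disjoint. By the choice of $\beta$, they contain no point of $X_\delta\cap H_\delta$ or of $X_\gamma$.

A *shift* is a tuple $\hat h(\bar a_{t_\delta})$, where $h$ fixes $X_\delta\cap H_\delta$ and moves the other points of $X_\delta$ within their windows, preserving order. By (a) and (b),
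$$\neg\varphi(\bar a_{t_\gamma},\bar b)\quad\text{for every shift }\bar b.\tag{1}$$

For $j<\chi^+$, let $\bar b_j$ be a shift that puts the points of each window in the $j$-th copy within $\Lambda'_{\epsilon_\delta}$. As $j$ increases, these positions approach the left end of that summand. For $\beta\le\xi<\delta$, let $\bar b^\xi$ be a shift that puts them in $\Lambda'_{\epsilon_\xi}$.

If $s\in\Lambda$ has index less than $\delta$, the $\Lambda'$-support of $\bar a_s$ lies in $H_\delta$, which contains no ordinal in $[\epsilon_\delta,\epsilon)$. So $\varphi(\bar a_s,\bar b_j)$ holds, by (a) and (b).

Both sides of the cut just below $\Lambda_\delta$ have cofinality greater than $\chi$. A $\Lambda$-support of $\bar b_j$ of size at most $\chi$ therefore misses a neighbourhood of this cut. By (b), $\varphi(\bar a_s,\bar b_j)$ holds for all sufficiently small $s\in\Lambda_\delta$. Since $\Lambda_\delta$ has coinitiality $\chi^{++}$, a single such $s$ works for all $j<\chi^+$.

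The $\Lambda'$-support of this $\bar a_s$ has size at most $\chi$. For large enough $j<\chi^+$ and $\xi<\delta$, it misses, in every window, the interval spanned by the positions of $\bar b^\xi$ and $\bar b_j$. Hence $\varphi(\bar a_s,\bar b^\xi)$ holds.

Finally, every entry of $\bar b^\xi$ belongs to $H_\delta$. So $\bar b^\xi$ has a $\Lambda$-support contained in $H_\delta$, with no indices in $[\delta,\theta)$. Both $s$ and $t_\gamma$ have indices in that interval. By (b), $\varphi(\bar a_{t_\gamma},\bar b^\xi)$ holds, contradicting (1). □
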